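\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.55cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dfin}{\mathbb{D}^\infty_0}
\newcommand{\Tinf}{\mathbb{T}^\infty}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\pint}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
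\DeclareMathOperator{\adj}{adj}

\title{Completeness of dilation systems:\\ the sharp range of Beurling's condition,\\ Kozlov's problem and the $p$-sine functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Beurling--Wintner problem asks for which $\varphi=\sum a_n\sqrt2\sin(\pi nx)$ the system $\{\varphi(nx)\}_{n\in\N}$ is complete in $L^2(0,1)$. Beurling's necessary condition is that the Bohr lift of $\sum a_nn^{-s}$ have no zeros. We prove that it is sufficient whenever the moments $\sum|a_n|^2\Omega(n)^k$ satisfy Carleman's condition, where $\Omega(n)$ is the number of prime factors of $n$, and that this growth condition is sharp. This settles the problem for all generators of positive Sobolev smoothness. We then determine the complete generators among the discontinuous functions of bounded variation. Their jumps must be at rational points, which completes the solution of a problem posed by Kozlov in 1950. Finally, we show that the eigenfunctions of the one-dimensional $p$-Laplacian are not complete, and so are not a basis, when $p$ is close to $1$.
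\end{abstract}

\section{Introduction}\label{sec intro}

A function $\varphi(x)=\sum_na_n\sqrt2\sin(\pi nx)$ in $L^2(0,1)$ can be regarded as an odd $2$-periodic function on $\R$. Wintner \cite{Wintner} and Beurling \cite{Beurling} asked, in 1944 and 1945, when its dilations $\varphi(nx)$ span $L^2(0,1)$. The stronger property of being a Riesz basis is well understood. Hedenmalm, Lindqvist and Seip \cite{HLS} showed that it holds exactly when the Bohr lift $F_\varphi$ of $D_\varphi(s)=\sum a_nn^{-s}$ is bounded above and below in modulus on the infinite polydisk. Antezana, Carando, Fern\'andez Vidal and Scotti \cite{ACFS} recently extended this to systems with two generators in $L^2([0,1]^d)$, motivated by bases of ReLU networks. Much less is known about completeness, which is equivalent to the cyclicity of $F_\varphi$ in the Hardy space of the infinite polydisk (see the survey \cite{Nik26}).

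Beurling noticed that $F_\varphi$ has no zeros if the system is complete. The converse is false, because of singular inner functions, and a central question is how far it can be saved. Neuwirth, Ginsberg and Newman \cite{NGN} proved it for polynomials, and Nikolski \cite{Nik12} for functions of finitely many variables that are holomorphic near the closed polydisk. Dan and Guo \cite{DG1} proved it for uniform limits of polynomials on an infinite polydisk of radius larger than $1$, and in particular when $\sum|a_n|n^\delta<\infty$ for some $\delta>0$. All these hypotheses force $F_\varphi$ to be bounded, which already excludes the square wave. Other known criteria use a multiplicative or special spectral structure, or information on $1/F_\varphi$ or on the range of $F_\varphi$ \cite{AN,DG1,HLS,Nik12,Nik26}.

Our main result, Theorem~\ref{thm main}, finds the exact regularity under which Beurling's condition is sufficient. Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity. The threshold is Carleman's condition for the moments $\sum_n|a_n|^2\Omega(n)^k$, and it is met as soon as
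\[
\sum_n|a_n|^2e^{c\sqrt{\Omega(n)}}<\infty\qquad\text{for some }c>0 .
\]
Since $\Omega(n)$ is typically of size $\log\log n$, this is a mild strengthening of $\varphi\in L^2$. It holds for all functions of bounded variation, for all functions in a Sobolev space of positive order, and whenever $a_n=O(n^{-1/2}(\log n)^{-1/2-\delta})$. Corollary~\ref{cor two} gives the corresponding criterion for the systems of \cite{ACFS}.

It remains to decide, for a given generator, whether $F_\varphi$ has zeros. We do this in two classical cases which, to our knowledge, were open. In 1950 Kozlov \cite{Kozlov} asked which indicator functions of intervals have complete dilations. Dan and Guo \cite{DG2} proved that there are exactly ten such intervals with rational endpoints. They use a theorem of Saias and Weingartner \cite{SW} on Dirichlet series with periodic coefficients, which is not available for irrational endpoints. Theorem~\ref{thm jumps} treats every discontinuous function of bounded variation: completeness holds if and only if $D_\varphi(s)$ is a shifted Dirichlet $L$-function times a zero-free absolutely convergent series. All the jumps are then at rational points, so the ten intervals are the full answer to Kozlov's question.

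The second case is that of the eigenfunctions $\sin_p(n\pi_px)$ of the $p$-Laplacian on $(0,1)$. Binding, Boulton, \v Cepi\v cka, Dr\'abek and Girg \cite{BBCDG} started the study of their basis properties. After \cite{BE,BL,BM} they are known to be a Riesz basis for all $p$ above a threshold of about $1.04$, and the question was whether this persists for every $p>1$. Theorem~\ref{thm psine} shows that it does not: for $p$ near $1$ they are not even complete.

The proof of Theorem~\ref{thm main} starts, as in \cite{NGN,DG1}, from the slices of $F=F_\varphi$ and the radial dilates $F_r(z)=F(rz)$. Those papers approximate $1$ by $F/F_r$, a quotient that we cannot control. We prove instead that every radial derivative $R^jF$ is a limit of polynomial multiples of $F$. This only involves the quotients $R^jF_r/F_r$, which depend logarithmically on the size of the slices, and hypercontractivity absorbs the logarithms. Quasi-analyticity then recovers the constant $1$ from the derivatives. The exponent $1/2$ is the one in Carleson's uniqueness theorem in the disk \cite{Carleson}. Theorem~\ref{thm jumps} rests on a quadratic identity for averages of the coefficients along the primes, which follows from the absence of zeros (Lemma~\ref{lem rigidity}). For Theorem~\ref{thm psine} we borrow Montgomery's idea \cite{Mont} of exploiting the inequality $4/\pi>1$ to produce zeros of approximations to $\zeta(s)$. We implement it with one block of large primes in place of contour integration.

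The results are stated in Section~\ref{sec results} and proved in Section~\ref{sec proofs}.

\subsection{Notation and conventions}\label{subsec notation}

\paragraph{The Bohr lift.} The letters $q,q'$ always denote primes, $e(\theta)=e^{2\pi i\theta}$, and $X\ll Y$ means $X=O(Y)$. For $z=(z_q)_q$ and $n=\prod q^{\alpha_q}$ we put $z(n)=\prod z_q^{\alpha_q}$. The Bohr lift of $D_\varphi$ is
\[
F_\varphi(z)=\sum_{n\ge1}a_n\,z(n).
\]
It converges absolutely on the set $\Dfin$ of finitely supported sequences with entries in the open unit disk $\D$. The functions $w\mapsto w(n)$ are orthonormal in $L^2(\Tinf)$. Their finite linear combinations are called polynomials, and their closed span is $H_2$. We write $\|\cdot\|_t$ for the norm of $L^t(\Tinf)$, and $[F]$ for the closure in $H_2$ of the polynomial multiples of $F$.

\paragraph{Completeness.} We call $\varphi$ \emph{complete} if $\{\varphi(nx)\}_{n\in\N}$ has dense span in $L^2(0,1)$. The map $\varphi\mapsto F_\varphi$ is unitary onto $H_2$ and sends $\varphi(nx)$ to $z(n)F_\varphi$. Hence $\varphi$ is complete if and only if $1\in[F_\varphi]$. \emph{Beurling's condition} is
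\begin{equation}\tag{B}\label{B}
F_\varphi(z)\ne0\qquad\text{for every }z\in\Dfin .
\end{equation}
For $z\in\Dfin$ the function $h_z(x)=\sum_nz(n)\sqrt2\sin(\pi nx)$ is continuous and nonzero, and $\int_0^1\varphi(nx)h_z(x)\,dx=z(n)F_\varphi(z)$. So \eqref{B} is necessary for the dilations to span $L^2(0,1)$, or even $L^1(0,1)$.

\paragraph{Classical results.} \emph{Carath\'eodory's inequality} says that if $g(\zeta)=\sum_{m\ge1}g_m\zeta^m$ satisfies $\Re g\le M$ in $\D$, then $|g_m|\le2M$. The \emph{Denjoy--Carleman theorem} \cite[Chapter~19]{Rudin} says the following. Let $(A_k)$ be positive and log-convex, with $\sum A_k^{-1/k}=\infty$. If $h\in C^\infty(\R)$ satisfies $\|h^{(k)}\|_\infty\le CA_k$ and $h^{(k)}(0)=0$ for all $k\ge0$, then $h=0$.

The facts on primes that we need can be found in \cite{IK}. We use Mertens' estimates, and the prime number theorem in the form
\begin{equation}\label{eq pnt}
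\sum_{q\le x}\frac{\log q}{q}=\log x+C+O\big((\log x)^{-4}\big)\qquad(x\ge2).
\end{equation}
For a bounded function $h$ on the primes we write, when the limit exists,
\[
\E_q\,h(q)=\lim_{X\to\infty}\Big(\sum_{q\le X}\frac1q\Big)^{-1}\sum_{q\le X}\frac{h(q)}q .
\]
Omitting finitely many primes does not change this average. By Dirichlet's theorem, if $h$ is $d$-periodic then $\E_q\,h(q)$ is the mean of $h$ over the units modulo $d$. By Vinogradov's equidistribution theorem, $\E_q\,e(q\theta)=0$ for irrational $\theta$.

\section{Main results}\label{sec results}

\subsection{The sharp range of Beurling's condition}

For $k\ge0$ let
\[
\mom_k(\varphi)=\sum_{n\ge1}|a_n|^2\,\Omega(n)^k .
\]

\begin{theorem}\label{thm main}
\begin{enumerate}[label=(\alph*)]
\item Suppose that all the $\mom_k(\varphi)$ are finite and that
\begin{equation}\label{eq carleman}
\sum_{k\ge1}\mom_k(\varphi)^{-1/(2k)}=\infty .
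\end{equation}
Then $\varphi$ is complete if and only if it satisfies \eqref{B}.
\item Let $(M_k)_{k\ge0}$ be any positive log-convex sequence with $\sum_{k\ge1}M_k^{-1/(2k)}<\infty$. There are a constant $C$ and a function $\varphi$, with $\mom_k(\varphi)\le C^kM_k$ for all $k\ge1$, which satisfies \eqref{B} and is not complete. Its coefficients are supported on the powers of $2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor classes}
Completeness is equivalent to \eqref{B} if, for some $\delta>0$, one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\sum|a_n|^2\exp\big(\delta\sqrt{\Omega(n)}\big)<\infty$;
\item $\sum|a_n|^2n^\delta<\infty$;
\item $a_n=O\big(n^{-1/2}(\log n)^{-1/2-\delta}\big)$.
\end{enumerate}
\end{corollary}

\begin{remark}
Condition (ii) holds for every $\varphi$ in a Sobolev space $H^s(0,1)$ with $s>0$, and so for all H\"older functions and all functions of bounded variation. With $\delta=0$, the bound in (iii) would not even imply $\varphi\in L^2$. The square root in (i) cannot be replaced by a smaller power: for $M_k=(k!)^{2+\varepsilon}$, optimizing in $k$ shows that the function of Theorem~\ref{thm main}(b) satisfies $|a_{2^m}|\ll\exp(-c\,m^{1/(2+\varepsilon)})$ for some $c>0$.
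\end{remark}

We turn to the systems of \cite{ACFS}. Given $\psi_j(t)=\sum_{n\ge1}\sqrt2\big(a^{(j)}_n\cos(2\pi nt)+b^{(j)}_n\sin(2\pi nt)\big)$ for $j=1,2$, let
\[
\mathfrak R_d(\psi_1,\psi_2)=\{1\}\cup\{\psi_1(\alpha\cdot x),\psi_2(\alpha\cdot x)\}_{\alpha\succ0},\qquad
\Theta(z)=\sum_{n\ge1}\begin{pmatrix}a^{(1)}_n&a^{(2)}_n\\ b^{(1)}_n&b^{(2)}_n\end{pmatrix}z(n).
\]
Here $\alpha$ runs over the vectors of $\Z^d$ whose first nonzero entry is positive.

\begin{corollary}\label{cor two}
Suppose that the four sequences $a^{(j)},b^{(j)}$ satisfy condition (ii) above, as is the case for all piecewise linear generators. Then, for every $d\ge1$, $\mathfrak R_d(\psi_1,\psi_2)$ is complete in $L^2([0,1]^d)$ if and only if $\det\Theta$ has no zeros in $\Dfin$.
\end{corollary}

\subsection{Generators with jumps: Kozlov's problem}

By a jump of $\varphi$ we mean a jump of its odd $2$-periodic extension. Thus there is a jump at $0$ if $\varphi(0^+)\ne0$, and at $1$ if $\varphi(1^-)\ne0$. The constant character $1$, whose $L$-function is $\zeta$, counts as primitive.

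\begin{theorem}\label{thm jumps}
Let $\varphi$ be a function of bounded variation with at least one jump. Then $\varphi$ is complete if and only if
\begin{equation}\label{eq factor}
D_\varphi(s)=L(s+1,\chi)\,G(s),
\end{equation}
where $\chi$ is a primitive Dirichlet character and $G(s)=\sum g_nn^{-s}$ satisfies $\sum|g_n|<\infty$, $g_1\ne0$, and $G(s)\ne0$ for $\Re s>0$.

In that case $\varphi$ is, on $(0,1)$, the sum of an affine function and a pure jump function, and all its jumps are at rational points. If there are finitely many jumps, $G$ is a Dirichlet polynomial.
\end{theorem}

In particular, no step function with a jump at an irrational point is complete. Together with the rational case \cite[Theorem~1.1]{DG2}, which is where the list below comes from, this gives the following.

\begin{corollary}\label{cor kozlov}
Let $0\le\alpha<\beta\le1$ be real numbers. The indicator function of $(\alpha,\beta)$ is complete if and only if $(\alpha,\beta)$ is one of
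\[
(0,1),\ (0,\tfrac12),\ (\tfrac12,1),\ (0,\tfrac23),\ (\tfrac13,\tfrac23),\ (\tfrac13,1),\ (\tfrac14,\tfrac34),\ (\tfrac15,\tfrac35),\ (\tfrac25,\tfrac45),\ (\tfrac16,\tfrac56).
\]
\end{corollary}

\begin{example}
Let $\varphi$ be continuous and of bounded variation on $[0,1]$, with $u=\varphi(0)$ and $v=\varphi(1)$ not both zero. By Theorem~\ref{thm jumps}, it can be complete only if it is affine. In that case $D_\varphi(s)=\frac{\sqrt2}{\pi}\zeta(s+1)(u+v-v2^{-s})$. So $\varphi$ is complete if and only if it is affine and $|v|\le|u+v|$.
\end{example}

\subsection{The \texorpdfstring{$p$}{p}-sine functions}

For $1<p<\infty$ put
\[
\arcsin_pu=\int_0^u(1-v^p)^{-1/p}\,dv\quad(0\le u\le1),\qquad \pi_p=2\arcsin_p1=\frac{2\pi}{p\sin(\pi/p)} .
\]
The function $\sin_p$ is the inverse of $\arcsin_p$ on $[0,\pi_p/2]$, extended so as to be symmetric about $\pi_p/2$, odd and $2\pi_p$-periodic. Up to scalar multiples, the functions $\sin_p(n\pi_px)$, $n\in\N$, are the eigenfunctions of the problem $-(|u'|^{p-2}u')'=\lambda|u|^{p-2}u$, $u(0)=u(1)=0$.

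\begin{theorem}\label{thm psine}
There is $p_0>1$ such that, for every $1<p<p_0$, the system $\{\sin_p(n\pi_px)\}_{n\in\N}$ is not complete in $L^t(0,1)$ for any $1\le t<\infty$. The same is true of the dilations of the trapezoidal wave $\min\{1,x/\varepsilon,(1-x)/\varepsilon\}$, $0\le x\le1$, for every sufficiently small $\varepsilon>0$.
\end{theorem}

Both families of generators converge to the square wave, which is complete.

\section{Proofs of the main results}\label{sec proofs}

An element of $H_2$ is \emph{$m$-homogeneous} if it only involves the $w(n)$ with $\Omega(n)=m$. Every $F\in H_2$ is the orthogonal sum of its homogeneous parts $F_m$, and its radial derivatives are $R^jF=\sum_mm^jF_m$. For functions of one variable we write $R=\zeta\,d/d\zeta$. The following is the main step in the proof of Theorem~\ref{thm main}.

\begin{proposition}\label{prop derivatives}
Let $F\in H_2$ have no zeros in $\Dfin$, and suppose that $\sum_mm^k\|F_m\|_2^2<\infty$ for every $k$. Then $R^jF\in[F]$ for every $j\ge1$.
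\end{proposition}

We need two lemmas. The first extends to smooth functions the bound $|f(1)|\le2^{\deg f}|f(r)|$ for zero-free polynomials used in \cite{NGN}. Estimates of this kind are familiar from the theory of smooth outer functions \cite{Shirokov}.

\begin{lemma}\label{lem zero free}
For each $k\ge1$ there is a constant $C_k$ with the following property. If $f$ is holomorphic and zero-free in $\D$ and $f^{(k)}$ is bounded, then
\[
|f(1)|\le C_k\big(|f(r)|+(1-r)^k\|f^{(k)}\|_\infty\big)\qquad(0\le r<1).
\]
\end{lemma}

\begin{proof}
Passing to $g(\zeta)=f(r+(1-r)\zeta)$, it suffices to prove that $\|g\|_\infty\le C_k(|g(0)|+\|g^{(k)}\|_\infty)$ for zero-free $g$. If this fails, there are zero-free $g_l$ with $\|g_l\|_\infty=1$ and $|g_l(0)|+\|g_l^{(k)}\|_\infty\to0$. The difference between $g_l$ and its Taylor polynomial of degree $k-1$ tends to $0$ uniformly. So a subsequence converges uniformly to a polynomial $P$ with $\|P\|_\infty=1$ and $P(0)=0$. This contradicts Hurwitz's theorem.
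\end{proof}

The second lemma is a consequence of the hypercontractive inequality for homogeneous polynomials \cite{Bayart}. We include the elementary case that we use.

\begin{lemma}\label{lem hyper}
Finite products of homogeneous elements of $H_2$ belong to $H_2$. If $P\in H_2$ is $m$-homogeneous and $u$ is measurable on $\Tinf$, then
\[
\|Pu\|_2\le\sqrt2\,\|P\|_2\,\|u\|_{4m+4}.
\]
\end{lemma}

\begin{proof}
An integer $n$ with $\Omega(n)=2m$ has at most $4^m$ divisors. For an $m$-homogeneous polynomial $P$, Cauchy--Schwarz therefore gives $\|P^2\|_2^2\le4^m\|P\|_2^4$, that is, $\|P\|_4\le2^{m/2}\|P\|_2$. Applying this to $P^2,P^4,\dots$ we get $\|P\|_t\le C_{m,t}\|P\|_2$ for all $t<\infty$. So these inequalities extend to every $m$-homogeneous $P\in H_2$, and $P$ is the limit of its partial sums in each $L^t$. The first claim follows.

For the second, let $\theta=1/(m+1)$. Since $\frac12=\frac{1-\theta}2+\frac\theta4+\frac\theta4$, H\"older's inequality gives
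\[
\|Pu\|_2\le\|P\|_2^{1-\theta}\|P\|_4^\theta\|u\|_{4/\theta}\le2^{m\theta/2}\|P\|_2\|u\|_{4m+4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop derivatives}]
We may assume that $F_0=F(0)=1$. Put
\[
\Phi_k(w)=\sum_{m\ge0}(1+m)^k|F_m(w)|,\qquad \Lambda(w)=1+\log\Phi_0(w)\ge1 .
\]

\emph{Step 1: admissible multipliers.} Call a function $u$ on $\Tinf$ \emph{tame} if $\|u\|_t=O(t^K)$ as $t\to\infty$, for some $K$. The norms $\|F_m\|_2$ decay faster than any power of $m$, so Lemma~\ref{lem hyper} shows that
\begin{equation}\label{eq tame 1}
\Phi_k\,u\in L^2(\Tinf)\qquad\text{for every $k$ and every tame }u .
\end{equation}
In particular $e^\Lambda$ is integrable. Since $\Lambda^t\le t^te^\Lambda$, all the powers of $\Lambda$ are tame. Moreover,
\begin{equation}\label{eq tame 2}
Fu\in[F]\qquad\text{for every tame }u\in H_2 .
\end{equation}
Indeed, let $v_l$ be the convolution of $u$, on $\Tinf$, with the product of the Fej\'er kernels of order $l$ in the first $l$ variables. Then $v_l$ is a polynomial, $\|v_l\|_t\le\|u\|_t$, and $v_l\to u$ in $L^t$ for every $t<\infty$. By Lemma~\ref{lem hyper} and dominated convergence,
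\[
\|F(u-v_l)\|_2\le\sqrt2\sum_m\|F_m\|_2\,\|u-v_l\|_{4m+4}\longrightarrow0 .
\]

\emph{Step 2: slices.} For almost every $w$ all the $\Phi_k(w)$ are finite, and the function
\[
f_w(\zeta)=\sum_{m\ge0}F_m(w)\zeta^m
\]
is smooth on $\overline\D$. It satisfies $f_w(0)=1$ and $(R^kf_w)(1)=R^kF(w)$, and both $|f_w^{(k)}|$ and $|R^kf_w|$ are bounded by $\Phi_k(w)$.

We claim that almost every $f_w$ is zero-free in $\D$. Let $F^X$ be obtained from $F$ by setting $z_q=0$ for $q>X$. Its slices $f^X_w$ are zero-free in $\D$ by hypothesis, and
\[
\int_{\Tinf}\|f_w-f_w^X\|_{H^2(\D)}^2\,dw=\|F-F^X\|_2^2\longrightarrow0 .
\]
Along a subsequence, $f_w^X\to f_w$ locally uniformly for almost every $w$. As $f_w(0)=1$, Hurwitz's theorem proves the claim. Note also that $F(\zeta w)=f_w(\zeta)\ne0$ for almost every $(\zeta,w)\in\T\times\Tinf$. Hence $F\ne0$ almost everywhere.

\emph{Step 3: logarithmic derivatives.} Let $g_w=\log f_w$, with $g_w(0)=0$. Since $\Re g_w\le\Lambda(w)$, the Taylor coefficients of $g_w$ are bounded by $2\Lambda(w)$. Thus, for $l\ge1$,
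\[
|R^lg_w(\zeta)|\le C_l\,\Lambda(w)(1-|\zeta|)^{-l-1}\le C_l\,\Lambda(w)^l(1-|\zeta|)^{-2l}.
\]
The quotient $R^jf_w/f_w$ is a fixed finite sum of products $R^{l_1}g_w\cdots R^{l_s}g_w$ with $l_1+\dots+l_s=j$ and all $l_i\ge1$. Therefore
\begin{equation}\label{eq log derivative}
\Big|\frac{R^jf_w(\zeta)}{f_w(\zeta)}\Big|\le\frac{C_j\,\Lambda(w)^j}{(1-|\zeta|)^{2j}} .
\end{equation}
For $0<r<1$ define $u_r(w)=(R^jf_w)(r)/f_w(r)$. This function is tame by \eqref{eq log derivative}. It also belongs to $H_2$. To see this, write $R^jf_w/f_w=\sum_mU_m(w)\zeta^m$. Each $U_m$ is a polynomial in $F_1,\dots,F_m$, so it lies in $H_2$ by Lemma~\ref{lem hyper}. By \eqref{eq log derivative} and Cauchy's estimates on a circle of radius between $r$ and $1$, the series $u_r=\sum U_mr^m$ converges in $L^2$. We conclude from \eqref{eq tame 2} that $Fu_r\in[F]$.

\emph{Step 4: the limit $r\to1$.} Lemma~\ref{lem zero free} with $k=2j$, together with \eqref{eq log derivative}, gives
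\[
|F(w)u_r(w)|\le C\big(|f_w(r)|+(1-r)^{2j}\Phi_{2j}(w)\big)|u_r(w)|\le C'\big(\Phi_j(w)+\Phi_{2j}(w)\Lambda(w)^j\big),
\]
with constants that depend only on $j$. The right-hand side does not depend on $r$, and it is in $L^2$ by \eqref{eq tame 1}. Since $f_w(1)=F(w)\ne0$ almost everywhere, $Fu_r\to R^jF$ almost everywhere as $r\to1$. By dominated convergence the limit holds in $L^2$, and so $R^jF\in[F]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm main}}

\begin{proof}[Proof of (a)]
Only the sufficiency of \eqref{B} has to be proved. Let $F=F_\varphi$, and assume that $F$ is not constant, since otherwise there is nothing to do. The numbers $\mom_k(\varphi)=\sum_mm^k\|F_m\|_2^2$ are then positive, and they form a log-convex sequence by Cauchy--Schwarz.

Let $G\in H_2$ be orthogonal to $[F]$, and put $c_m=\pint{F_m,G_m}$. By Proposition~\ref{prop derivatives},
\[
\sum_mc_mm^j=\pint{R^jF,G}=0\qquad(j\ge0).
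\]
The function $h(t)=\sum_mc_m\cos(\sqrt m\,t)$ is smooth, with
\[
\|h^{(k)}\|_\infty\le\sum_m|c_m|m^{k/2}\le\|G\|_2\,\mom_k(\varphi)^{1/2}.
\]
All its derivatives vanish at $0$: the odd ones by symmetry, and the even ones by the previous identity. By \eqref{eq carleman} and the Denjoy--Carleman theorem, $h=0$. Its mean value on $\R$ is $c_0=a_1\pint{1,G}$, and $a_1=F(0)\ne0$. So $1$ is orthogonal to every such $G$, that is, $1\in[F]$.
\end{proof}

\begin{proof}[Proof of (b)]
The sequence $\lambda_j=(M_j/M_{j-1})^{1/2}$, $j\ge1$, is nondecreasing, so $\lambda_j\ge(M_j/M_0)^{1/(2j)}$. Hence $S=\sum_{j\ge1}1/\lambda_j$ is finite, and $j\le S\lambda_j$. Put $A_j=2^j\lambda_1\cdots\lambda_j=2^j(M_j/M_0)^{1/2}$. Then
\begin{equation}\label{eq Aj}
(j+1)A_j\le SA_{j+1}\qquad(j\ge0).
\end{equation}

We use the classical infinite convolution of box functions. Let $\lambda_0=1$, and let $g$ be the density of $1+\sum_{j\ge0}U_j/\lambda_j$, where the $U_j$ are independent and uniform on $[0,1]$. It is supported in $[1,2+S]$. Differentiating once each of the convolution factors with indices $1,\dots,j$, we see that $\|g^{(j)}\|_\infty\le A_j$. In particular $g$ is smooth. Its Laplace transform
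\[
\widetilde g(s)=e^{-s}\prod_{j\ge0}\frac{1-e^{-s/\lambda_j}}{s/\lambda_j}
\]
has no zeros in $\Re s>0$.

The Laguerre functions $\ell_m(t)=e^{-t/2}L_m(t)$, $m\ge0$, are an orthonormal basis of $L^2(0,\infty)$ \cite[Chapter~5]{Szego}. They satisfy $\mathscr L\ell_m=m\ell_m$, where $\mathscr Lh=-(th')'+(\frac t4-\frac12)h$, and
\[
\sum_{m\ge0}\ell_m(t)\zeta^m=\frac{e^{-ts(\zeta)}}{1-\zeta},\qquad s(\zeta)=\frac{1+\zeta}{2(1-\zeta)} .
\]
Let $c_m=\pint{g,\ell_m}$. Then $f(\zeta)=\sum c_m\zeta^m=\widetilde g(s(\zeta))/(1-\zeta)$ is zero-free in $\D$. So $\varphi=\sum_mc_m\sqrt2\sin(2^m\pi x)$, whose Bohr lift is $f(z_2)$, satisfies \eqref{B}.

The same expansion, applied to $g(\cdot+1)$, shows that $f\in I\,H^2(\D)$, where $I(\zeta)=e^{-s(\zeta)}$ is inner. Hence $[F_\varphi]\subset I(z_2)H_2$. Every $G$ in this subspace satisfies $|G(0)|\le e^{-1/2}\|G\|_2$, so $1\notin[F_\varphi]$ and $\varphi$ is not complete.

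It remains to estimate the moments. We have
\[
(\mathscr Lh)^{(j)}=-t\,h^{(j+2)}-(j+1)h^{(j+1)}+\big(\tfrac t4-\tfrac12\big)h^{(j)}+\tfrac j4h^{(j-1)} .
\]
By \eqref{eq Aj} and induction on $l$, we get $\|(\mathscr L^lg)^{(j)}\|_\infty\le C_0^lA_{j+2l}$ for all $j$ and $l$, with $C_0$ depending only on $S$. For $h=\mathscr L^lg$, integration by parts gives $\pint{h,\ell_m}=m^lc_m$. Thus
\[
\mom_{2l}(\varphi)=\int h^2\,dt,\qquad \mom_{2l+1}(\varphi)=\pint{\mathscr Lh,h}=\int\Big(t\,(h')^2+\big(\tfrac t4-\tfrac12\big)h^2\Big)dt .
\]
In both cases $\mom_k(\varphi)\le C_1^kA_k^2\le C^kM_k$ for $k\ge1$.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor classes} and~\ref{cor two}}

\begin{proof}[Proof of Corollary~\ref{cor classes}]
Since $x^k\le(2k)!\,\delta^{-2k}e^{\delta\sqrt x}$, condition (i) gives $\mom_k(\varphi)^{1/(2k)}=O(k)$, and \eqref{eq carleman} follows. For the other two conditions it is then enough to find $\rho>1$ with $\sum|a_n|^2\rho^{\Omega(n)}<\infty$. In case (ii) we take $\rho=2^\delta$, because $2^{\Omega(n)}\le n$. In case (iii) we take $1<\rho<\min\{2,1+2\delta\}$. Then
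\[
\sum_{n\le x}\frac{\rho^{\Omega(n)}}n\le\prod_{q\le x}\Big(1-\frac\rho q\Big)^{-1}\ll(\log x)^\rho,
\]
so the integers with $2^j\le\log n<2^{j+1}$ contribute $O(2^{j(\rho-1-2\delta)})$, which is summable in $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor two}]
Let $\mathcal M$ be the closure in $H_2\oplus H_2$ of the functions $\Theta P$, where $P$ is a $\C^2$-valued polynomial. By the orthogonal decomposition along primitive directions in \cite[Section~3]{ACFS}, the system is complete if and only if $\mathcal M=H_2\oplus H_2$. If $\det\Theta(z)=0$ for some $z\in\Dfin$, then the values at $z$ of the elements of $\mathcal M$ lie in a proper subspace of $\C^2$, and the system is not complete.

Conversely, suppose that $\Delta=\det\Theta$ has no zeros. Write $\|\sum g_nz(n)\|_{(\delta)}^2=\sum|g_n|^2n^\delta$. As $n$ has $O(n^{\delta/2})$ divisors, Cauchy--Schwarz gives $\|GH\|_{(\delta/2)}\le C\|G\|_{(\delta)}\|H\|_{(\delta)}$. So $\|\Delta\|_{(\delta/2)}<\infty$, and $[\Delta]=H_2$ by Corollary~\ref{cor classes}. The same inequality, applied to the tails of the entries of $\adj\Theta$, shows that the columns $(\Delta,0)^T$ and $(0,\Delta)^T$ of $\Theta\adj\Theta$ belong to $\mathcal M$. Since $\mathcal M$ is invariant under multiplication by polynomials, it contains $[\Delta]\oplus[\Delta]$.
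\end{proof}

\subsection{Proof of Theorem~\ref{thm jumps}}

For a bounded sequence $c$ and a bounded function $\eta$ on the primes, we define
\[
(T_\eta c)(m)=\E_q\,\eta(q)\,c(mq),
\]
provided that the average exists for every $m\in\N$. We write $*$ for the Dirichlet convolution, and recall that it has no zero divisors.

\begin{lemma}\label{lem rigidity}
Let $c$ be bounded, and suppose that $F(z)=\sum_nc(n)z(n)/n$ has no zeros in $\Dfin$. If $b=T_\eta c$ and $T_\eta b$ exist, then
\[
c*T_\eta b=b*b .
\]
\end{lemma}

\begin{proof}
We may assume that $|c|\le1$ and $|\eta|\le1$. Fix $z\in\Dfin$, supported on the primes $q\le X_0$, and put
\[
\gamma(k)=\sum_m\frac{c(mk)z(m)}m,\qquad K=\sum_m\frac{|z(m)|}m<\infty .
\]
Note that $\gamma(1)=F(z)\ne0$. Given $\rho\ge1$, let $I$ and $J$ be the sets of primes in $(X_0,X]$ and in $(X,Y]$. We take $X$ and $Y$ so large that $\lambda_I=\sum_{q\in I}1/q$ and $\lambda_J=\sum_{q\in J}1/q$ are at least $\rho$. Let $\E_{q\in I}$ and $\E_{q\in J}$ be the averages over these sets with weights $1/q$.

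For $|s|,|t|<\rho$, let $g(s,t)$ be the value of $F$ at the point obtained from $z$ by setting $z_q=s\eta(q)/\lambda_I$ for $q\in I$ and $z_q=t\eta(q)/\lambda_J$ for $q\in J$. This point lies in $\Dfin$. So $g$ is holomorphic and zero-free, and
\[
|g(s,t)|\le K\prod_{q\in I\cup J}\Big(1-\frac{|z_q|}q\Big)^{-1}\le Ke^{4\rho}.
\]
Apply Carath\'eodory's inequality on the complex lines through the origin. It shows that the quadratic part of $\log(g/\gamma(1))$ is bounded by $2(4\rho+\log(K/|\gamma(1)|))$ on the bidisk of radius $\rho$. Its coefficient of $st$ is therefore $O(1/\rho)$. This coefficient is $(g\,g_{st}-g_sg_t)/g^2$ evaluated at the origin, so
\[
\Big|\gamma(1)\,\E_{q\in I}\E_{q'\in J}\,\eta(q)\eta(q')\gamma(qq')-\big(\E_{q\in I}\,\eta(q)\gamma(q)\big)\big(\E_{q'\in J}\,\eta(q')\gamma(q')\big)\Big|\le\frac{C}\rho ,
\]
where $C$ does not depend on $\rho$, $X$ or $Y$. Let $Y\to\infty$, then $X\to\infty$, and finally $\rho\to\infty$. By dominated convergence in the sum defining $\gamma$,
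\[
\sum_m\frac{c(m)z(m)}m\ \sum_m\frac{(T_\eta b)(m)z(m)}m=\Big(\sum_m\frac{b(m)z(m)}m\Big)^2 .
\]
This holds for every $z\in\Dfin$, and the lemma follows by comparing coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm jumps}]
Let $\nu$ be the distributional derivative of $\xi\mapsto\varphi(2\xi)/(\sqrt2\,\pi)$ on $\R/\Z$. It is an even finite measure, and it has an atom at $\xi$ exactly when $\varphi$ jumps at $2\xi$. Integration by parts gives
\[
c(n):=na_n=\int e(n\xi)\,d\nu(\xi).
\]
Suppose that $\eta$ is a finite linear combination of exponentials $q\mapsto e(q\theta)$, for instance a periodic function. By dominated convergence $T_\eta c$ exists, and
\begin{equation}\label{eq T}
(T_\eta c)(m)=\int\E_q\big[\eta(q)e(mq\xi)\big]\,d\nu(\xi).
\end{equation}
In Steps 1--4 we assume that $\varphi$ satisfies \eqref{B}, so that Lemma~\ref{lem rigidity} applies to $c$. We write $\phi$ and $\mu$ for the functions of Euler and M\"obius.

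\emph{Step 1: the averages detect atoms.} For $\xi_0\in\R/\Z$ and $m,d\in\N$, let
\[
\eta_{m,d}(q)=e(-mq\xi_0)\,\mathbf 1_{q\equiv1\ (\mathrm{mod}\ d)} .
\]
We claim that if $(T_{\eta_{m,d}}c)(m)=0$ for all $m$ and $d$, then $\nu(\{\xi_0\})=0$. By Vinogradov's theorem, only the points $\xi\in\xi_0+\Q$ contribute to \eqref{eq T}. Hence
\[
\phi(d)\,(T_{\eta_{m,d}}c)(m)=\sum_{r\in\Q/\Z}\nu(\{\xi_0+r\})\cdot\phi(d)\,\E_q\big[\mathbf 1_{q\equiv1\ (\mathrm{mod}\ d)}\,e(mqr)\big].
\]
The factor after the dot has modulus at most $1$, and it equals $e(mr)$ when $dr\in\Z$. Taking $d=l!$ and letting $l\to\infty$, we get $\sum_r\nu(\{\xi_0+r\})e(mr)=0$ for every $m\ge1$. The Ces\`aro mean in $m$ of this expression is $\nu(\{\xi_0\})$, which proves the claim.

\emph{Step 2: there are no irrational atoms.} Let $\theta$ be irrational, $\eta(q)=e(-q\theta)$ and $b=T_\eta c$. By \eqref{eq T}, $|b(m)|\le|\nu|(E_m)$, where $E_m=\{\xi:m\xi-\theta\in\Q/\Z\}$. These sets are pairwise disjoint: a point in two of them would be rational, and then so would $\theta$. Thus $b(m)\to0$, and so $T_\eta b=0$. Lemma~\ref{lem rigidity} gives $b*b=0$, that is, $b=0$. If $\xi_0$ is irrational, each $\eta_{m,d}$ is a linear combination of such exponentials $\eta$. Step 1 then shows that $\nu(\{\xi_0\})=0$.

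\emph{Step 3: a single character.} As $\varphi$ has a jump, $\nu$ has an atom $\xi_0$, which is rational. By Step 1, $T_\eta c\ne0$ for some periodic $\eta$. Outside a finite set of primes, $\eta$ is a linear combination of primitive Dirichlet characters. So $b=T_{\overline\chi}\,c\ne0$ for some primitive character $\chi$, with conductor $d_0$, say. By \eqref{eq T},
\[
b=\sum_{\xi\in\Q/\Z}\nu(\{\xi\})\,b_\xi,\qquad b_\xi(m)=\E_q\,\overline\chi(q)e(mq\xi).
\]
If $\xi=a/d$ in lowest terms, $b_\xi(m)$ is the mean of $\overline\chi(u)e(mua/d)$ over the units $u$ modulo $dd_0$. So $b_\xi(mq)=\chi(q)b_\xi(m)$ when $q\nmid dd_0$. It follows that $T_{\overline\chi}\,b_\xi=b_\xi$, and hence $T_{\overline\chi}\,b=b$. Lemma~\ref{lem rigidity} now reads $c*b=b*b$. Since $b\ne0$, we obtain
\begin{equation}\label{eq c=b}
c(m)=\sum_{\xi\in\Q/\Z}\nu(\{\xi\})\,b_\xi(m)\qquad(m\ge1).
\end{equation}
Both sides make sense for $m\in\Z$, and both are even in $m$ because $\nu$ is even. The right-hand side is the Fourier transform of a finite measure $\nu'$ carried by $\Q/\Z$. Hence $\nu-\nu'$ is a multiple of Lebesgue measure. This means that $\varphi$ is an affine function plus a pure jump function with jumps at rational points.

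\emph{Step 4: the factorization.} Let $\xi=a/d$ as above. If $d_0\nmid d$, then $\chi$, being primitive, is nontrivial on the group of units congruent to $1$ modulo $d$, and $b_\xi=0$. If $d_0\mid d$, M\"obius inversion gives
\[
\phi(d)\,b_\xi(m)=\sum_{l\mid d}\mu(l)\overline\chi(l)\sum_{v=1}^{d/l}\overline\chi(v)\,e\Big(\frac{mav}{d/l}\Big).
\]
Only the $l$ coprime to $d_0$ contribute, and for them $d/l=nd_0$ with $n\in\N$. Split the inner sum into classes modulo $d_0$. It vanishes unless $n\mid m$, and in that case it equals $n\,\chi(am/n)\,\tau(\overline\chi)$, where $\tau(\overline\chi)$ is the Gauss sum. Therefore
\[
\sum_m\frac{b_\xi(m)}{m^{s+1}}=L(s+1,\chi)\,G_\xi(s),\qquad
G_\xi(s)=\frac{\chi(a)\tau(\overline\chi)}{\phi(d)}\sum_{ln=d/d_0}\mu(l)\overline\chi(l)\,n^{-s}.
\]
Put $G_\xi=0$ if $d_0\nmid d$. The number of divisors of $d$ is $O(\phi(d))$, so the coefficients of the Dirichlet polynomials $G_\xi$ have uniformly bounded $\ell_1$ norms. By \eqref{eq c=b}, the factorization \eqref{eq factor} holds with $G=\sum_\xi\nu(\{\xi\})G_\xi$. This series has summable coefficients, and it is a Dirichlet polynomial if there are finitely many jumps.

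\emph{Step 5: conclusion.} Suppose that \eqref{eq factor} holds with $\sum|g_n|<\infty$. The Bohr lift of $L(s+1,\chi)$ is $\prod_q(1-\chi(q)z_q/q)^{-1}$, which has no zeros in $\Dfin$. So \eqref{B} holds if and only if the Bohr lift of $G$ has no zeros in $\Dfin$. For a Dirichlet series that converges absolutely in $\Re s>0$, this is equivalent to having $g_1\ne0$ and no zeros in $\Re s>0$ \cite[Section~2.2]{DG2}.

A complete $\varphi$ satisfies \eqref{B}, so by Steps 1--4 it has all the properties in the statement. Conversely, a factorization as in the statement implies \eqref{B}. Since $a_n=O(1/n)$, Corollary~\ref{cor classes} shows that $\varphi$ is then complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm psine}}

We consider functions $W\in C^1(0,\infty)$ such that
\begin{equation}\label{eq W}
|W(\xi)|\le\min\{1,1/\xi\},\qquad|W(\xi)-1|\le\xi,\qquad|\xi W'(\xi)|\le2 .
\end{equation}
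The Mellin transform $\int_0^\infty W(\xi)\xi^{s-1}d\xi$ converges for $0<\Re s<1$ and extends meromorphically to $|\Re s|<1$. Its value at $s=i$ is
\[
\kappa(W)=\frac1i+\int_0^1(W(\xi)-1)\,\xi^{i-1}d\xi+\int_1^\infty W(\xi)\,\xi^{i-1}d\xi ,
\]
and $|\kappa(W)|\le3$.

\begin{proposition}\label{prop zero}
For every $\kappa_0>0$ there is $N_0$ with the following property. If $W$ satisfies \eqref{eq W}, $|\kappa(W)|\ge\kappa_0$, and $N\ge N_0$ is real, then
\[
F(z)=\sum_{n\ \rm odd}W\Big(\frac nN\Big)\frac{z(n)}n
\]
has a zero in $\Dfin$.
\end{proposition}

\begin{proof}
Put $\lambda=\log N$ and $y=\exp(\lambda^{9/10})$. Throughout, $N$ is large and the implied constants are absolute.

\emph{Small primes.} For $3\le q\le y$, choose $z_q$ with $|z_q|=\frac9{10}$ and $z_q(q^{-i}-1)=\frac9{10}|q^{-i}-1|$. Let $\mathcal S$ be the set of positive integers whose prime factors all lie in $[3,y]$, and let
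\[
Z(s)=\sum_{m\in\mathcal S}\frac{z(m)}{m^s}=\prod_{3\le q\le y}(1-z_qq^{-s})^{-1}.
\]
Mertens' estimates give $\sum_{m\in\mathcal S}1/m\ll\lambda$ and $|Z(1)|\gg1/\lambda$. By \eqref{eq pnt} and partial summation,
\[
\log\Big|\frac{Z(1+i)}{Z(1)}\Big|=\frac9{10}\sum_{q\le y}\frac{|q^{-i}-1|}q+O(1)=\frac9{10}\int_1^{\log y}|e^{-iu}-1|\,\frac{du}u+O(1).
\]
The periodic function $|e^{-iu}-1|$ has mean $4/\pi$, so the last integral is $\frac4\pi\log\log y+O(1)$. Thus
\begin{equation}\label{eq ratio}
|Z(1+i)|\gg\lambda^{\omega}\,|Z(1)|,\qquad\omega=\frac{81}{100}\cdot\frac4\pi>1 .
\end{equation}
The large elements of $\mathcal S$ are negligible. With $\sigma=1/\log y$ we have $q^\sigma\le e$ for $q\le y$, and Rankin's trick gives
\begin{equation}\label{eq rankin}
\sum_{m\in\mathcal S,\ m>N^{1/6}}\frac1m\le N^{-\sigma/6}\prod_{3\le q\le y}\Big(1-\frac eq\Big)^{-1}\ll\lambda^3\exp\big(-\tfrac16\lambda^{1/10}\big)\ll\lambda^{-4}.
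\end{equation}

\emph{Large primes.} Let $\mathcal Q$ be the set of primes in $(N^{2/3},N^2]$. For a complex number $t$ with $|t|\le\frac12$, put
\[
z_q=t\,q^{i}\,\frac{\log q}{2\lambda}\qquad(q\in\mathcal Q),
\]
and set all the remaining coordinates equal to $0$. Then $z\in\Dfin$, and $F(z)$ is a holomorphic function of $t$. We group its terms by the number of prime factors of $n$ in $\mathcal Q$, counted with multiplicity. If there are at least two, then $|W(n/N)|\le N^{-1/3}$, and these terms contribute $O(N^{-1/3}\lambda)$ in total. Hence
\[
F(z)=A+tB+O(N^{-1/3}\lambda),
\]
where
\[
A=\sum_{m\in\mathcal S}\frac{z(m)}mW\Big(\frac mN\Big),\qquad
B=\frac1{2\lambda}\sum_{m\in\mathcal S}\frac{z(m)}m\,V(m),\qquad
V(m)=\sum_{q\in\mathcal Q}\frac{\log q}q\,q^i\,W\Big(\frac{mq}N\Big).
\]
By \eqref{eq W} and \eqref{eq rankin}, $A=Z(1)+O(\lambda^{-4})$.

We have $V(m)\ll\lambda$ for every $m$. Let now $m\le N^{1/6}$. The function $x\mapsto x^iW(mx/N)$ is bounded by $1$, and its derivative is bounded by $3/x$, so its variation on $[N^{2/3},N^2]$ is $O(\lambda)$. By \eqref{eq pnt} and the change of variables $\xi=mx/N$,
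\[
V(m)=\Big(\frac Nm\Big)^i\int_{mN^{-1/3}}^{mN}W(\xi)\,\xi^{i-1}d\xi+O(\lambda^{-3}).
\]
For $0<a\le1\le b$, \eqref{eq W} gives $\int_a^bW(\xi)\xi^{i-1}d\xi=\kappa(W)+ia^i+O(a+1/b)$. Therefore
\[
V(m)=\kappa(W)N^im^{-i}+iN^{2i/3}+O(\lambda^{-3})\qquad(m\le N^{1/6}).
\]
We sum over $m$, using \eqref{eq rankin} for the tails, and obtain
\[
2\lambda B=\kappa(W)N^i\,Z(1+i)+iN^{2i/3}Z(1)+O(\lambda^{-2}).
\]
By \eqref{eq ratio} and $|Z(1)|\gg1/\lambda$, we have $|B|\gg\kappa_0\lambda^{\omega-1}|Z(1)|$ once $N$ is large in terms of $\kappa_0$. On the other hand, $F(z)-tB=O(|Z(1)|)$ for $|t|\le\frac12$. Since $\omega>1$, Rouch\'e's theorem gives a zero with $|t|<\frac12$ when $N$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm psine}]
Let $k:[0,\infty)\to[0,1]$ be nonincreasing and supported in $[0,\pi N/2]$, with $\int k=1$ and $\int v\,k(v)\,dv\le1$. Let $\varphi(x)=\int_0^{\pi Nx}k$ on $[0,\frac12]$, and $\varphi(1-x)=\varphi(x)$. Then $a_n=0$ for even $n$, and for odd $n$ an integration by parts gives
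\[
a_n=\frac{2\sqrt2}{\pi n}\,W\Big(\frac nN\Big),\qquad W(\xi)=\int_0^\infty k(v)\cos(\xi v)\,dv .
\]
This function $W$ satisfies \eqref{eq W}. The bounds $|W|\le1$ and $|W-1|\le\xi$ are immediate. The other two follow by integrating by parts, since $k$ and $v\,k(v)$ have total variation at most $1$ and $2$ on $(0,\infty)$. By Proposition~\ref{prop zero}, \eqref{B} fails as soon as $N$ is large and $\kappa(W)$ stays away from $0$.

The trapezoidal wave corresponds to $k=\mathbf 1_{[0,1]}$ and $N=1/(\pi\varepsilon)$. Here $W(\xi)=\sin\xi/\xi$, whose Mellin transform $-\Gamma(s-1)\cos(\pi s/2)$ does not vanish at $s=i$.

The function $\sin_p(\pi_px)$ corresponds to $k=\sin_p'\cdot\mathbf 1_{[0,\pi_p/2]}$ and $N=\pi_p/\pi$, which tends to $\infty$ as $p\to1$. On its support, $k=(1-\sin_p^p)^{1/p}$ decreases from $1$ to $0$. Since $(1-u^p)^{1/p}\ge1-u$, we have
\[
\int v\,k(v)\,dv=\int_0^1\arcsin_pu\,du\le\int_0^1\log\frac1{1-u}\,du=1 .
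\]
As $p\to1$, $\arcsin_pu\to\log\frac1{1-u}$, and therefore
\[
W(\xi)=\int_0^1\cos(\xi\arcsin_pu)\,du\longrightarrow\int_0^\infty e^{-v}\cos(\xi v)\,dv=\frac1{1+\xi^2}.
\]
The Mellin transform of the limit is $\pi/(2\sin(\pi s/2))$. By \eqref{eq W} and dominated convergence, $\kappa(W)\to\pi/(2\sin(\pi i/2))\ne0$.

So, for $\varepsilon$ small and for $p$ close to $1$, $F_\varphi$ vanishes at some $z\in\Dfin$. The continuous function $h_z$ of Section~\ref{subsec notation} then annihilates all the dilations of $\varphi$, which cannot span any $L^t(0,1)$.
\end{proof}

\begin{remark}
The exponent $\omega$ in \eqref{eq ratio} is barely larger than $1$, so the proof yields a value of $p_0$ extremely close to $1$. We do not determine the exact set of $p$ for which the $p$-sine functions are a basis. Nor do we give a criterion for arbitrary $\varphi\in L^2(0,1)$. That problem contains the description of the cyclic vectors of $H^2(\D^2)$, and Theorem~\ref{thm main}(b) shows that beyond Carleman's condition the answer is no longer given by the zeros of $F_\varphi$.
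\end{remark}

\end{document}
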